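# Recognizing the unknot in diagrams of bounded treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $w$ we decide in polynomial time whether a knot diagram of treewidth at most $w$ represents the unknot. The degree of the polynomial does not depend on $w$. In particular this applies to closed braids on any fixed number of strands. The problems solved along the way are: how to find a nearly shortest compressing curve for a planar surface; how to test for compressibility in a 3–manifold described by boundedly many mapping classes; and how to know when we may stop compressing and conclude that the knot is knotted.

## 1 Introduction

This paper concerns the time needed to decide whether a diagram with $k$ crossings represents the unknot. Birman and Hirsch [BH] convert the diagram to a closed $n$–braid, where $n$ is the number of Seifert circles, and search a list of foliated discs. Their Halting Theorem ends the search at discs with $2^{O(n+k)}$ vertices, which gives no polynomial bound even for $n=4$. We obtain a polynomial bound for every $n$, and for a much larger class of diagrams. The *treewidth* of a diagram is that of its underlying 4–valent graph.

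**Theorem 1.1.** *There is an absolute constant $\nu$ with the following property. For every $w$ there is an algorithm which decides, in time $O(k^\nu)$, whether a diagram with $k$ crossings and treewidth at most $w$ represents the unknot. The implied constant depends only on $w$.*

Closed $n$–braids and $2n$–plats have treewidth $O(n)$. Vogel's moves [Vo] turn a diagram with $n$ Seifert circles into a closed $n$–braid with $O(n^2)$ more crossings. Hence:

**Corollary 1.2.** *For each $n$, the unknot can be recognized in time $O(k^\nu)$ among closed $n$–braids, among $2n$–plats, and among diagrams with $n$ Seifert circles.*

The method has four parts.

1. We cut the knot along spheres into pieces, each described by boundedly many mapping classes.
2. We show that if a piece has a compressing disc, then one of these classes can be traded for boundedly many simpler ones. Induction gives a test for compressibility.
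3. We shorten compressing curves by an analogue of lattice reduction.
4. We compress the spheres as long as short curves exist, and prove that for the unknot they always do.

Related work is as follows.

- Haken [Hak] gave the first algorithm. The problem lies in NP [HLP] and in co-NP [La1].
- Closed 3–braids are classified in [BM]. Bodlaender, Burton, Fomin and Grigoriev [BBFG] solve the problem in linear time for treewidth 2. They ask about larger treewidth, and note that polynomial time is open already for treewidth 3; see also [LdM]. This is the closest earlier result, and Theorem 1.1 gives polynomial time for every $w$.
- Lackenby has announced a quasi-polynomial algorithm for all diagrams [La2], and has given an algorithm based on hierarchies [La3]. A quasi-polynomial bound does not imply Theorem 1.1. A preprint of Musick [Mu] claims polynomial time for all diagrams. We have not verified that claim and do not use it.

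Several of our tools adapt known ideas. Bounding distance in the curve graph by counting saddles comes from Hartshorn [Har], Bachman and Schleimer [BS], and Li [Li]. The division into compressible, $I$–bundle and rigid cases appears in [Li], [MS] and [BMNS]. Our nearest point argument refines the disc surgery of Masur and Minsky [MM], using the surgeries of [HPW] and [PS]. The reduction procedure is modelled on [LLL], and the search for short paths is due to Webb [We].

We do not obtain polynomial time for all diagrams, and we do not estimate the dependence on $w$. The algorithm for a given $w$ has finitely many constants and tables built in, whose existence we prove. Thus the result is fixed-parameter tractability in the non-uniform sense.

Section 2 collects the results which we quote. Section 3 contains the algorithms on surfaces, and Section 4 the test for compressibility. The halting theorem is proved in Section 5, and the algorithm is assembled in Section 6.

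## 2 Curves, surfaces and tangles

Let $Y$ be a compact connected planar surface with $h$ boundary circles. Let $\mathrm{Mod}(Y)$ be its group of mapping classes fixing the boundary pointwise. A *curve* is a simple closed curve which is not null-homotopic in the surface. It is *essential* if it is not parallel to the boundary. When $h\ge3$, fix arcs $\mathcal T$ cutting $Y$ into hexagons, and call $\ell(a)=i(a,\mathcal T)$ the *length* of $a$.

Systems of arcs and curves are stored by their normal coordinates, in binary. Mapping classes are stored as words in fixed generators, in which Dehn twists may carry binary exponents.

**Definition.** An algorithm is *fast* if, on an input of size $s$, it takes time $O(s^\nu)$ and has output of size $O(s)$. Here $\nu$ is absolute. The implied constants, and the phrases "bounded" and "finite list", may depend on the surfaces and manifolds which have been fixed.

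Running boundedly many fast algorithms in succession is fast, with the same $\nu$.

**Fact 2.1** ([AHT], [EN], [Be], [DW]; see [Dy] for surfaces which need not be orientable). *On a fixed surface with boundary the following are fast:*

- *(a) composing, inverting and applying mapping classes, computing intersection numbers, cutting a system along fixed curves, and listing its components with multiplicities;*
- *(b) **standardizing** a system $x$ of disjoint arcs and curves, that is, finding $g$ such that the components of $g^{-1}x$ lie in a finite list;*
- *(c) writing a class in $\mathrm{Mod}(Y)$ which preserves a fixed curve as a product of classes supported on its two sides.*

*The sequence of crossings of an arc or curve with the edges, which may first be subdivided, can be computed as a straight-line program in polynomial time. Such programs can be freely and cyclically reduced, truncated, and have their letters counted in polynomial time* [Sc]. *The degrees are absolute.*

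For $h\ge4$, let $d$ be the distance in the graph whose vertices are the essential arcs and curves, with edges for disjointness. We realize vertices as geodesics in a cusped hyperbolic metric. A *unicorn* of two arcs is an embedded arc made of an initial segment of each.

**Fact 2.2.** *The metric $d$ is hyperbolic, is bounded in terms of intersection number, and is quasi-isometric to the metric of the curve graph (the Farey graph if $h=4$)* [KP]. *Every unicorn of $a$ and $b$ is essential and lies a bounded distance from any geodesic joining $a$ to $b$* [HPW].

The paper [HPW] treats the arc graph. For planar $Y$ that graph is isometrically embedded in ours, since a curve in the interior of a geodesic can be replaced by an arc on the side away from its two neighbours.

In the next three facts $N$ is a compact, orientable, irreducible 3–manifold. A curve on $\partial N$ is *compressing* if it bounds a disc in $N$.

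**Fact 2.3** ([Bo], [CM]). *Let $Y\subset\partial N$ have no compressing boundary circle. A **complete system** is a minimal family $\Delta$ of disjoint compressing curves such that compressing $Y$ along them gives an incompressible surface. A neighbourhood of $Y$ and the discs is a compression body. It is unique up to isotopy, and every compressing curve on $Y$ bounds a disc in it.*

Let $\Gamma\subset\partial N$ be a graph. A surface is *clean* if it misses $\Gamma$. A surface $F$ is *$\partial$–compressible towards* a region of $\partial N-\Gamma$ if some disc, with interior missing $F$, is bounded by an arc in that region and an arc in $F$ which does not cut a clean disc off $F$. We call $F$ *essential* if it is incompressible and is $\partial$–compressible towards no region.

**Fact 2.4** ([Mat, Section 3.3 and Theorem 4.1.36]). *Suppose that $\partial N-\Gamma$ is incompressible and that $N$ has a triangulation, possibly singular, with $\Gamma$ in the 1–skeleton. Let $F$ be connected, two-sided and essential, and neither a sphere nor a disc meeting $\Gamma$ at most twice. Then $F$ can be isotoped, preserving $\Gamma$, to a normal surface whose connected summands are all essential. None of them is a sphere, a projective plane or a clean disc.*

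**Fact 2.5** ([JS]). *Let $R\subset\partial N$ be incompressible. There is a submanifold $\Sigma$ meeting $\partial N$ in an incompressible subsurface of $R$, as follows. Each component is an $I$–bundle meeting $\partial N$ in its horizontal boundary, or a Seifert space meeting $\partial N$ in annuli and tori. Every $\pi_1$–injective map of an annulus into $(N,R)$ is homotopic, as a map of pairs, into $R$ or into $\Sigma$.*

**Fact 2.6** ([HLP, Lemma 6.1], as used in [BH]). *If the exterior of an unknot is triangulated with $t$ tetrahedra, then it contains a meridian disc made of $2^{O(t)}$ normal pieces.*

Finally, a *tangle* is the complement in $S^3$ of some open balls, called *holes*, together with a properly embedded 1–manifold. We require the union of the strands and the boundary spheres to be connected. The compression body of Fact 2.3 is the exterior of a tangle, with one inner hole for each component of $Y-\Delta$.

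## 3 Simplifying a mapping class

### 3.1 Splitting a tangle

If $A$ is a non-empty set of boundary circles of $Y$, let $Y_A$ be $Y$ with the other circles capped off. Let $f_A:\mathrm{Mod}(Y)\to\mathrm{Mod}(Y_A)$ be the induced map, which is computed letter by letter.

Suppose that a curve $c$ divides the boundary circles into sets $A$ and $B$. We identify the $A$–side of $c$, with a disc attached, with $Y_A$, by matching that disc with the capped $B$–side.

Now let $Y$ lie in a boundary sphere of a tangle, and let $c$ bound a disc $E$ in the exterior. Then $E$ and the $B$–side of the sphere bound a ball. If we erase the strands and fill the holes in that ball, it can be collapsed. Therefore:

$(\ast)$ *The $A$–side of $E$, with its boundary identified with $Y_A$ as above, is obtained from the tangle by erasing the strands and holes attached to $B$. It depends only on $A$, and not on $c$.*

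**Lemma 3.1.** *Fix a curve $c_0$. Given $c$ with the same partition $(A,B)$, we can find, fast, a class $g$ with $g(c_0)=c$, $f_A(g)=1$ and $f_B(g)=1$. If $c_0$ and $c$ both compress in the exterior of a tangle, then $g$ extends to a homeomorphism of the exterior which is the identity on the rest of the boundary.*

*Proof.* Standardizing gives $g_1$ with $g_1(c_0)=c$. Remove from the $A$–side of $c_0$ a neighbourhood of an arc joining $c_0$ to a circle of $A$. This embeds $Y_A$ in $Y$, and gives a homomorphism $j_A:\mathrm{Mod}(Y_A)\to\mathrm{Mod}(Y)$ with $f_Aj_A=\mathrm{id}$ and $f_Bj_A=1$. Define $j_B$ likewise, and put
$$g=g_1\,j_A(f_Ag_1)^{-1}\,j_B(f_Bg_1)^{-1}.$$
For the last claim, cut along discs bounded by $c_0$ and by $c$. By $(\ast)$ and $f_A(g)=f_B(g)=1$, the map $g$ extends over each of the two sides. The extensions can be matched on the disc. ∎

### 3.2 Short compressing curves

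Let $\Delta=\{\sigma_1,\dots,\sigma_m\}$ be a complete system for a compression body. For $I\subset\Delta$, let $Y[I]$ be $Y$ cut along $I$ and capped off with discs, called *scars*. Curves disjoint from $I$ are *$I$–isotopic* or *$I$–trivial* if they are isotopic or null-homotopic in $Y[I]$. Lengths are always measured in $Y$.

**Lemma 3.2** (tightening along $I$). *We can replace each curve of $\Delta-I$, fast, by a shortest curve in its $I$–isotopy class, so that the result is again a complete system.*

*Proof.* Work in a component $Z$ of $Y$ cut along $I$, and let $\hat Z$ be its image in $Y[I]$, with the scars included. The arcs $\mathcal T\cap Z$ fill $Z$, and length is intersection number with them. Standardize them, record their multiplicities as weights, and add arcs of weight zero to get a decomposition into hexagons. The dual graph now comes from a finite list.

The *cost* of a path in this graph is the vector consisting of its weight followed by the number of times it crosses each edge. Costs are ordered lexicographically. After subdividing, label each edge by at most one letter, so that paths read their images in the free group $\pi_1\hat Z$.

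We use matrices over the $(\min,+)$ semiring, as in Benois's construction for automata over free groups. Let $X_a$ record the costs of the edges labelled $a$. Let $X$ record the least costs of paths reading the trivial element. We find $X$ by starting from constant paths and unlabelled edges, and iterating two rules: concatenate two trivial paths, or enclose one between $a$ and $a^{-1}$. Boundedly many iterations suffice, since an optimal derivation need not repeat a pair of endpoints along a branch.

Suppose that $\sigma\in\Delta-I$ reads the cyclically reduced word $a_1\cdots a_r$. The least cost of a closed path homotopic to $\sigma$ in $\hat Z$ is then the least diagonal entry of $XX_{a_1}\cdots XX_{a_r}$. We evaluate this product along a straight-line program for the word.

Draw an optimal path as a loop. If it is not simple, it has an embedded monogon or bigon in $\hat Z$ [HS, Theorem 2.7]. Deleting the monogon, or exchanging the sides of the bigon, removes crossings without raising the cost. So the optimum is attained by a curve. Its normal coordinates are part of the cost, so it is unique and we have computed it.

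Two of these optimal curves, in minimal position, are disjoint. Otherwise an exchange across a bigon in $\hat Z$ would give the same two curves with fewer crossings. The new system is isotopic to the old one in $Y[I]$, so it is complete. ∎

**Proposition 3.3.** *Given a non-empty complete system, we can find, fast, a compressing curve whose length is at most $3/2$ times the least possible.*

*Proof.* Put $\epsilon=3^{-m-2}$ and $I_t=\{\sigma_1,\dots,\sigma_{t-1}\}$. A *round* has three steps.

1. Number the curves in order of increasing length.
2. Tighten along $I_2,I_3,\dots,I_m$ in turn.
3. Tighten along whichever $I\subset\Delta$ makes the product of the lengths least.

If the round multiplies the product of the lengths by less than $1-\epsilon$, begin another. Otherwise undo step 3 and output $\sigma_1$. No step lengthens a curve, and there are $O(s)$ rounds, so this is fast.

The final system has three properties.

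- (a) $\ell(\sigma_u)\ge(1-\epsilon)\ell(\sigma_t)$ for $u\ge t$.
- (b) For every $I$, a curve $I$–isotopic to $\sigma\in\Delta-I$ has length at least $(1-\epsilon)\ell(\sigma)$.
- (c) For $u\ge t$, the curve $\sigma_u$ is shortest in its $I_t$–isotopy class.

The stopping rule gives (a) and (b), and step 2 gives (c) for $t=u$. For smaller $t$ use downward induction. Since $\sigma_t$ is shortest in its class, a competitor to $\sigma_u$ can be pushed off $\sigma_t$, across bigons in $Y[I_t]$, without being lengthened. It is then $I_{t+1}$–isotopic to $\sigma_u$.

Let $\lambda_t$ be the least length of a compressing curve which misses $I_t$ and is not $I_t$–trivial. Thus $\lambda_{m+1}=\infty$. We prove by downward induction that $\lambda_t\ge\frac23\ell(\sigma_t)$. The case $t=1$ is the proposition.

Let $J=\{\sigma_t,\dots,\sigma_{t'}\}$, and let $\mu$ be the greatest length in $J$. Here $t'\ge t$ is the first index for which $t'=m$ or $\ell(\sigma_{t'+1})>3\mu$. Put $I'=I_t\cup J$. Then $\mu\le3^m\ell(\sigma_t)$. By induction, every compressing curve which misses $I'$ and has length at most $2\mu$ is $I'$–trivial.

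Suppose that $\lambda_t<\frac23\ell(\sigma_t)$. Let $\omega$ realize $\lambda_t$ and meet $J$ as few times as possible. By (c), it forms no bigon with $J$ in $Y[I_t]$. We shall find a curve $\sigma''$, of length less than $\frac79\ell(\sigma_t)$, which bounds a disc in $Y[I']$ containing a scar of some $\sigma_j\in J$. Such a curve is $(I'-\{\sigma_j\})$–isotopic to $\sigma_j$. Then (a) and (b) give $\ell(\sigma'')\ge(1-\epsilon)^2\ell(\sigma_t)$, a contradiction.

If $\omega$ misses $J$, take $\sigma''=\omega$. Otherwise make the discs bounded by $\omega$ and by $J$ meet only in arcs. There are two outermost arcs on the disc of $\omega$. One of them cuts off a segment $\beta\subset\omega$ which crosses $\mathcal T$ at most $\ell(\omega)/2$ times and has its ends on some $\sigma_u\in J$. Surgery of $\sigma_u$ along $\beta$ gives compressing curves $\sigma'$ and $\sigma''$, missing $I'$, with
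$$\ell(\sigma')+\ell(\sigma'')\le\ell(\sigma_u)+\ell(\omega)<2\mu.$$

Both are therefore $I'$–trivial. They cobound a pair of pants with $\sigma_u$. Every component of $Y[I']$ has boundary, so exactly one of the two regions beyond the pants is a disc in $Y[I']$. Say it is the one bounded by $\sigma''$. That disc contains a scar from $J$, because there are no bigons in $Y[I_t]$.

Also $\sigma'$ is $(I'-\{\sigma_u\})$–isotopic to $\sigma_u$. So (b) gives
$$\ell(\sigma'')\le\epsilon\mu+\ell(\omega)<\tfrac79\ell(\sigma_t),$$
as required. ∎

### 3.3 Nearest points

For the rest of this section $h\ge4$ and $o$ is a fixed essential curve. "Near" means at bounded distance in $d$.

**Lemma 3.4.** *Let $\alpha$ and $\beta$ be segments of two vertices which cross exactly three times. Then a regular neighbourhood of $\alpha\cup\beta$ has an essential boundary curve $c(\alpha,\beta)$.*

*Proof.* The neighbourhood is a pair of pants. It does not lie in a disc or a peripheral annulus. If it did, it would lift to a parabolic cylinder, where two simple geodesics cross at most twice. If none of its boundary circles were essential, they would therefore cut off discs and collars, and we would have $h\le3$. ∎

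If boundedly many segments cross one another boundedly often, then the curves $c(\cdot,\cdot)$ and the unicorns made from them have bounded intersection numbers. So they are near one another. We use this repeatedly.

**Definition.** A *target* is a set $\Omega$ of vertices, with a group $\mathcal G\le\mathrm{Mod}(Y)$ preserving it, of one of three kinds.

- *Rigid:* $\Omega$ is one curve and $\mathcal G$ is trivial.
- *Compressible:* $\Omega$ is the non-empty set of compressing curves of a compression body. The group $\mathcal G$ consists of the classes which extend over it, fixing the rest of its boundary.
- *Twisted:* $\Omega=\{a:d(a,\tau a)\le1\}$, where $\tau$ is a free orientation-reversing involution of $Y$. The group $\mathcal G$ consists of the lifts of classes on $Y/\tau$ which fix the boundary.

**Lemma 3.5.** *Fix a target. Given $g\in\mathrm{Mod}(Y)$, we can find, fast, a class $g'\in\mathcal G$ such that*
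$$d(go,g'o)+d(g'o,\omega')\le d(go,\omega')+O(1)\qquad\text{for all }\omega'\in\Omega.$$

*Proof.* The rigid case is trivial. In the other cases we find $g'$ such that $g'o$ is near a geodesic from $go$ to $\omega'$, for every $\omega'\in\Omega$.

*Compressible case.* Put $x=g\mathcal T$. Proposition 3.3, applied after changing coordinates by $g$, gives $\omega\in\Omega$ for which $i(\omega,x)$ is within a factor $3/2$ of the minimum. Lemma 3.1 gives $g'\in\mathcal G$ with $g'o$ near $\omega$.

Let $\omega'\in\Omega$, and let $b$ be an arc disjoint from $\omega'$. If $\omega'$ misses $\omega$ we are done. Otherwise an outermost arc on the disc of $\omega'$ cuts off a segment $\beta\subset\omega'$ whose interior misses $\omega$. Both surgeries of $\omega$ along $\beta$ lie in $\Omega$, so
$$\tfrac43\,i(\omega,x)\le i(\omega,x)+2|\beta\cap x|.$$
Hence some arc $a$ of $x$ has $|\beta\cap a|\ge i(\omega,a)/6$.

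If $i(\omega,a)\le12$, then $\omega$ is near $a$, which is near $go$. Otherwise, by averaging, some segment $\alpha\subset a$ crosses $\beta$ three times and $\omega$ at most 30 times. Then $c(\alpha,\beta)$ is near $\omega$. If $b$ crosses $\alpha$ at most twice, this curve is also near $b$, and we are done.

If not, let $b^*$ be an initial segment of $b$ which crosses $\alpha$ three times. It misses $\beta$, so $c(\alpha,b^*)$ is near $c(\alpha,\beta)$. It is also near the unicorn which follows $a$ until it first meets $b^*$ and then returns along $b^*$. Now apply Fact 2.2.

*Twisted case.* Use a $\tau$–invariant metric, and let $a$ be the image under $g$ of a fixed arc. If $a$ misses $\tau a$, put $u=a$. Otherwise take the shortest initial segment of $a$ which meets its own image under $\tau$. We find it by binary search on the number of crossings with $\tau a$, using Fact 2.1. Its last point lies on $\tau a$, and returning from there along $\tau a$ gives a unicorn $u$.

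In $Y/\tau$ the arc $u$ runs until it first meets itself and then goes back. It can therefore be perturbed to be embedded there, so $d(u,\tau u)\le1$. Standardizing in $Y/\tau$ gives $g'\in\mathcal G$ with $g'o$ near $u$.

Now $u$ is near a geodesic $[a,\tau a]$. By hyperbolicity it is near $[a,\omega']$ or near $[\tau a,\tau\omega']$. In the second case $\tau u$, and hence $u$, is near $[a,\omega']$. ∎

**Proposition 3.6.**

*(a) Fix two targets. Given $\phi$, we can find, fast, classes $g_\pm\in\mathcal G^\pm$ with*
$$d(o,g_+^{-1}\phi g_-o)\le d(\Omega^+,\phi\Omega^-)+O(1).$$

*(b) Fix $R$ and a homeomorphism $\iota$ of $Y$. Given $\phi$, put $\psi=\iota\phi$. We can list $O(s)$ classes $g$, each found fast, with this property: if $\psi$ moves some vertex a distance at most $R$, then $d(go,\psi go)$ is bounded for one of them.*

*Proof.* (a) Put $x=\phi o$. Apply Lemma 3.5 to project $x$ to a point $p^+=g_+o$ near $\Omega^+$. Apply it again to project $p^+$ to a point $p^-=\phi g_-o$ near $\phi\Omega^-$. Let $q^+\in\Omega^+$ and $q^-\in\phi\Omega^-$ realize the distance $R$ between these sets. Put $\delta=d(p^+,p^-)$. Up to bounded errors,
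$$\begin{aligned}
d(x,p^+)+d(p^+,q^+)&\le d(x,q^+)\le d(x,p^-)+d(p^-,q^-)+R,\\
\delta+d(p^-,x)&\le d(p^+,x),\\
\delta+d(p^-,q^-)&\le d(p^+,q^-)\le d(p^+,q^+)+R.
\end{aligned}$$
Adding these gives $2\delta\le2R+O(1)$.

(b) We test points along a path, as in [BW]. Fix an arc $a$ and put $b=\psi a$. If they are disjoint, $g=1$ will do. Otherwise, for $T=1,2,4,\dots$, let $\alpha_T$ be the initial segment of $a$ with $T$ crossings with $b$. The last of these segments is all of $a$. Let $u_T$ be the unicorn which follows $b$ until it first meets $\alpha_T$. We list the classes which standardize the $u_T$.

For $T\ge3$, averaging gives a segment $\beta\subset b$ which crosses $\alpha_T$ three times and $\alpha_{2T}$ boundedly often. Then $c(\alpha_T,\beta)$ is near both $u_T$ and $u_{2T}$. The first few $u_T$ are near $b$, and the last is near $a$. So the $u_T$ form a coarse path which stays near $[a,b]$, and one of them is near the midpoint $y$ of $[a,b]$.

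Suppose that $d(q,\psi q)\le R$. Then $d(a,q)$ and $d(b,q)$ differ by at most $R$, so $y$ is near the centre of the triangle $a,b,q$. Hence $y$ is near the points at distance $d(a,b)/2$ along $[a,q]$ and along $[b,q]$. The second point is near the corresponding point of $[b,\psi q]$, which is the $\psi$–image of the first. So $y$ is near $\psi y$. ∎

### 3.4 Factoring

**Proposition 3.7.** *For each $R$ there is a fast procedure, which succeeds whenever $d(o,\phi o)\le R$, for writing $\phi$ as a product of boundedly many factors. Each factor either belongs to a finite list, or is supported on a subsurface which comes from a finite list and has fewer than $h$ boundary circles.*

*Proof.* We use distance in the curve graph. We treat the condition $\mathrm{dist}(a,\phi b)\le R$, for any fixed curves $a$ and $b$, by induction on $R$. If $\phi b=a$, use Fact 2.1(c).

Otherwise it suffices to find a class $g$, supported on the two sides of $a$, such that
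$$\mathrm{dist}(a',g^{-1}\phi b)\le R-1$$
for some $a'$ in a finite list. We then try each $a'$.

If $h=4$, take $a=\infty$ in the Farey graph. Twist about $a$ to put $\phi b$ in $[0,2)$, and let $a'\in\{0,1,2\}$. If $h\ge5$ and $\phi b$ misses $a$, standardize $\phi b$ in its side of $a$.

In the remaining case we follow [We, Section 4]. For a curve $y$ crossing $a$, let $\kappa(y)$ be the set of isotopy classes of the arcs into which $a$ cuts it. Choose $g$ to standardize $\kappa(\phi b)$. Let $a=y_0,y_1,\dots,y_r=g^{-1}\phi b$ be a geodesic.

For $j\ge3$ the system $\kappa(y_j)$ fills both sides of $a$, and it is disjoint from $\kappa(y_{j-1})$. Only finitely many arc systems are disjoint from a filling one. So $\kappa(y_2)$ lies in a finite list. For each member of that list choose, if possible, an essential curve $a'\ne a$ which misses both it and $a$. The curve $y_1$ shows that this is possible for $\kappa(y_2)$, and the curve chosen then misses $y_2$. ∎

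## 4 Testing for compressibility

**Definition.** A *scheme* consists of:

- a compact connected orientable 3–manifold $M_0$;
- disjoint planar surfaces $Y_i$, with boundary, in its interior;
- tori $T_j\subset\partial M_0$;
- a *test surface* $S\subset\partial M_0-\bigcup T_j$, which is a torus or is planar with at least four boundary circles.

An *input* consists of *parameters* $\phi_i\in\mathrm{Mod}(Y_i)$ and slopes $r_j$ on $T_j$. It defines a manifold $M$: cut along each $Y_i$, reglue by $\phi_i$, and fill each $T_j$ along $r_j$. The input is *admissible* if every closed surface in $M$ separates, as happens when $M\subset S^3$.

**Example.** Let $M_0$ be the exterior of a knot which is a closed $n$–braid. Let $Y_1$ be a slightly shrunken page, and let $S=\partial M_0$. The inputs give all closed $n$–braids with the same permutation. Such a braid is unknotted exactly when $S$ compresses.

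**Theorem 4.1.** *For each scheme there is a fast algorithm which, given an admissible input, finds a curve on $S$ compressing in $M$ or correctly reports that there is none.*

If $Y_i$ has at most three boundary circles, then $\phi_i$ is a product of boundary twists. Regluing is then Dehn surgery on fixed curves, and we replace $Y_i$ by tori. So we assume that $Y_i$ has $h_i\ge4$ boundary circles.

The *weight* of a scheme is the multiset of the $h_i$, together with a 1 for each $T_j$. The weight decreases when an entry is replaced by finitely many smaller ones, or by none. This ordering is well-founded.

Let $N$ be $M_0$ with the blocks $H_i=Y_i\times[-1,1]$ removed. It does not depend on the input. Its *faces* are the *sides* $Y_i^\pm=Y_i\times\{\pm1\}$, the *sutures* $\partial Y_i\times[-1,1]$, the $T_j$, and $S$. We take $\phi_i$ to be the identification of $Y_i^-$ with $Y_i^+$ through $H_i$. Let $\Gamma$ consist of the boundaries of the faces and a graph which cuts the rest of $\partial N$ into discs.

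We use induction, first on the weight and then on the maximal number of disjoint, non-parallel, incompressible tori in $N$ which are not boundary parallel. We count this number as $\infty$ if $N$ is reducible. Every step will either give the answer or pass, fast, to at most two lower schemes from a finite list. When a step changes $M$ by a homeomorphism which moves $S$, we undo that change on the output.

### 4.1 Special cases

We take these cases in order.

**(1) $S$ compresses in $N$, or there are no parameters.** The answer is fixed.

**(2) $N$ is reducible.** Decompose $N$ along spheres, cap them off, and keep the component of $M_0$ containing $S$. The same curves on $S$ compress as before.

**(3) The core of a suture bounds a disc in $N$.** Add that disc to $Y_i$ and extend $\phi_i$ by the identity. This lowers $h_i$.

**(4) $N$ contains an incompressible torus $T$ which is not boundary parallel.** By admissibility, $T$ divides $M$ into $M_1$ and $M_2\supset S$. Use induction to test $T$ in $M_1$.

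Suppose first that $T$ is incompressible there. Then a curve on $S$ compresses in $M$ exactly when it does in $M_2$. Indeed, either $T$ is incompressible in $M$, or $M_2$ is the connected sum of a solid torus bounded by $T$ and a manifold containing $S$.

Suppose instead that $T$ compresses in $M_1$, along a slope $r$. Then the filling $M_2(r)$ is a connected summand of $M$, and we pass to it. In this event $M_1$ contains a parameter, because $T$ is incompressible in $N$. So the weight has not increased, and the number of tori has dropped.

**(5) A component of $N$ containing some $T_j$ is Seifert fibred.** Its boundary consists of tori, so it has no sides and equals $M_0$. If some $r_j$ is the fibre slope, then the fibre on $S$ compresses. Otherwise $M$ is Seifert fibred, and $S$ compresses exactly when the base is a disc with at most one cone point. The curve is then found from homology.

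From now on every $T_j$ is incompressible in $N$, since otherwise its component would be a solid torus.

**(6) An incompressible side of $Y_i$, shrunk by a collar, is one end of a product $Y_i\times I\subset N$ whose other end lies in $S$ or in a side of some $Y_{i'}$ with $i'\ne i$.** The homeomorphism $\phi_i\times\mathrm{id}$ transfers $\phi_i$ to the other end, and we delete $Y_i$.

Assume now that none of (1)–(6) applies.

Suppose that a product as in (6) has its other end in the opposite side of $Y_i$. That end is then the whole side, up to collars, by Euler characteristic and planarity. We call such a $Y_i$ *circular*. The product gives a homeomorphism $\iota_i:Y_i^+\to Y_i^-$, and we put $\psi_i=\iota_i\phi_i$.

Each side of a non-circular $Y_i$ is of one of three kinds:

- *compressible*;
- *twisted*, meaning that it is incompressible and is, up to a collar, the horizontal boundary of a twisted $I$–bundle in $N$;
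- *rigid*, in all other cases.

Compressible and twisted sides carry targets $(\Omega_i^\pm,\mathcal G_i^\pm)$ in the evident way. The classes in $\mathcal G_i^\pm$ extend over $N$, fixing the rest of $\partial N$. The targets for rigid sides are chosen next.

### 4.2 The general case: estimating boundary curves

Let $N'$ be $N$ cut along complete systems of discs for all the compressible sides. By Fact 2.3 it is well defined, and its faces are incompressible. Annuli and $I$–bundles in $N'$ can be moved off the scars, so they also lie in $N$. In the next lemma a *band* is a clean essential annulus or Möbius band in $N'$.

**Lemma 4.2.**

*(a) Each rigid side contains an essential curve $\gamma$ which has intersection number zero with the boundary of every band.*

*(b) If some band meets $T_j$, then every such band is an annulus with just one end on $T_j$, and all these ends have the same slope.*

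*Proof.* (a) Apply Fact 2.5 to $N'$, with $R$ the union of the faces other than the sutures. An end of a band on a suture can be slid into a side. So every essential curve in the boundary of a band is homotopic into $\Sigma\cap R$.

If the part of $\Sigma\cap R$ in our side has an essential boundary curve, take that curve for $\gamma$. Otherwise this part consists of peripheral annuli and possibly a copy of the whole side. A copy of the whole side would bound an $I$–bundle, and we would be in case (6), the circular case or the twisted case. So there are only peripheral annuli, and any essential $\gamma$ will do.

(b) Suppose that a band has all its boundary on $T_j$. A neighbourhood of the band and $T_j$ is Seifert fibred. By (2) and (4), each torus in its frontier is boundary parallel or bounds a solid torus. The fibration then extends over the component of $N$, contrary to (5).

Suppose that two annuli have different slopes on $T_j$. We may make all their crossings on $T_j$ have the same sign. An arc of intersection starting on $T_j$ then ends on another face. It conjugates a copy of $\mathbb Z^2\le\pi_1T_j$ into the group of that face. So that face is a torus and the component is $T^2\times I$, again contrary to (5). ∎

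The target of a rigid side is $\{\gamma\}$. The *test slopes* on $T_j$ are the slope in (b) if some band meets $T_j$. Otherwise they are any two fixed slopes which cross once. For a surface $F$, put
$$\|F\|=-\chi(F)+2|F\cap\Gamma|.$$

**Lemma 4.3.** *Let $F\subset N$ be two-sided and incompressible, with boundary in the faces, meeting the sutures in spanning arcs. Suppose that it is $\partial$–compressible towards no face except perhaps $S$.*

*(a) Each compressible side has a compressing curve which misses $F$.*

*(b) Suppose that no component of $F$ is a sphere or a clean disc. If $\gamma$ is a test slope or the target of a rigid side, then $i(\gamma,\partial F)=O(\|F\|)$.*

*(c) On a twisted side, $\partial F$ is $\tau$–invariant. If $Y_i$ is circular, then $\iota_i$ carries $\partial F\cap Y_i^+$ to $\partial F\cap Y_i^-$. Both statements hold up to isotopy and peripheral circles.*

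*Proof.* (a) Let $E$ be a compressing disc. An innermost circle or outermost arc of $E\cap F$ on $E$ cuts a clean disc off $F$. Surgering $E$ along an innermost such disc gives a compressing disc which meets $F$ less. So we may make $E$ miss $F$. Repeating the argument gives complete systems of discs which miss $F$.

(b) First $\partial$–compress $F$ towards $S$ as often as possible, and discard clean discs. This does not increase $\|F\|$ or change the boundary on the other faces. It creates no $\partial$–compression towards them, since a disc for one could be kept away from $S$. By (a) we may regard $F$ as an essential surface in $N'$. We may also assume that it is connected.

Fix a triangulation of $N'$ in which the rigid sides have no interior vertices. Let each $T_j$ have one vertex, with the test slopes as edges. By Fact 2.4, $F$ is a sum of fundamental surfaces $F_l$, drawn from a finite list. None is a sphere, a projective plane or a clean disc. So either $\|F_l\|\ge1$, or $\|F_l\|=0$ and $F_l$ is closed or a band. In the second case $i(\gamma,\partial F_l)=0$, by Lemma 4.2.

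The quantity $\|\cdot\|$ is additive under normal sum, so it remains to compare $i(\gamma,\partial F)$ with the summands. On $T_j$ it is at most the weight of $F$ on the edge $\gamma$, to which bands contribute nothing.

On a rigid side, take a hyperbolic metric in which the vertices are ideal points. Then $\gamma$ and all the $\partial F_l$ can be realized at once as geodesics in normal position. The normal sum resolves their crossings, so
$$i(\gamma,\partial F)\le\sum_l i(\gamma,\partial F_l)=O\Big(\sum_l\|F_l\|\Big).$$

(c) Let $Y$ be an incompressible side. The double of $F$ is incompressible in the double of $N$ along $Y$, so it is $\pi_1$–injective. It follows that, in the universal cover of $N$, each lift of $F$ meets each lift of $Y$ in at most one component.

So for any closed loop $y\subset Y$, the number $i(y,\partial F)$ is the translation length of $y$ on the tree dual to the lifts of $F$. It therefore depends only on the free homotopy class of $y$ in $N$. Now $y$ is freely homotopic to $\tau y$ in the twisted case, and to $\iota_iy$ in the circular case. Intersection numbers with closed loops determine a system of arcs and curves up to peripheral circles. ∎

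### 4.3 The general case: counting saddles

**Proposition 4.4.** *There is a constant $R$, depending only on the scheme, such that if $S$ compresses in $M$ then one of the following holds.*

1. *$d(\Omega_i^+,\phi_i\Omega_i^-)\le R$ for some non-circular $Y_i$.*
2. *$\psi_i$ moves some vertex a distance at most $R$, for some circular $Y_i$.*
3. *Some $r_j$ has intersection number at most $R$ with each test slope on $T_j$.*

*Proof.* Let $L$ be the union of the $\partial Y_i\times\{0\}$ and the cores of the filling solid tori. Choose a compressing disc $D$ for $S$ with $v=|D\cap L|$ least.

**Step 1: positioning the disc.** We may assume that $D$ meets the solid tori in meridian discs, and meets each $H_i$ in a product $c\times[-1,1]$. It then meets the sutures in *vertical arcs*, one for each point on the $\partial Y_i\times\{0\}$. Subject to this, take the number of circles in the systems $c$ to be least. Disc swaps show that none of these circles is null-homotopic in $Y_i$, and that $F=D\cap N$ is incompressible.

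If $F$ is $\partial$–compressible towards a side, perform the $\partial$–compression by pushing a strip of $D$ into $H_i$. If this creates a boundary circle which is null-homotopic in the side, then that circle bounds a disc component of $F$. Push the disc into $H_i$ as well. The surface $F$ stays incompressible. The process stops, since each step cuts $F$ along an essential arc.

Each $H_i$ is now divided into *layers* by *levels* $c_0,\dots,c_m$, running from $Y_i^-$ to $Y_i^+$. Consecutive levels differ by one saddle and possibly a null-homotopic circle which has been removed. Since $D$ is two-sided, they can be isotoped to be disjoint in $Y_i$. No level has a null-homotopic circle. No level has an inessential arc either, since an outermost one would let us reduce $v$ by two.

For the same reason $F$ is not $\partial$–compressible towards a suture. A $\partial$–compression towards $T_j$ would make a component of $F$ an annulus with both ends on $T_j$. That annulus would close up to a sphere in $D$, which is absurd. So Lemma 4.3 applies to $F$.

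**Step 2: choosing windows.** Label a level $+$ if it contains a curve which compresses on the side $Y_i^+$. Label it $-$ if it contains one which compresses on the side $Y_i^-$. If opposite labels occur on equal or consecutive levels, then conclusion 1 holds. Otherwise choose a *window* of levels $c_a,\dots,c_b$ in each $H_i$, as follows.

- If $c_m$ is labelled $-$, take $a=b=m$. Otherwise, if $c_0$ is labelled $+$, take $a=b=0$. We call these windows *degenerate*, and think of them as thin products.
- In the remaining case let $c_{a-1}$ be the last level labelled $-$, with $a=0$ if there is none. Let $c_{b+1}$ be the first later level labelled $+$, with $b=m$ if there is none. Then $a\le b$, and no level in the window is labelled.

**Step 3: the count.** Remove the meridian discs from $D$ and slit it along the vertical arcs. The resulting surface $P$ has $\chi(P)=1-v$. For a piece $X$ of $P$, cut out by levels, put
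$$\mathrm{ind}(X)=\chi(X)-\tfrac12(\text{number of vertical sides of }X).$$
This is additive. It is positive on a connected piece only if that piece is a disc with no vertical sides.

Let $F_0$ be $F$ without its clean discs. Divide $P$ into three parts: $F_0$, the layers in the windows, and the rest. The first two parts have no component of positive index.

Consider a disc in the third part which has no vertical sides. Its boundary is null-homotopic in $N$, once the layers outside the windows are absorbed into $N$. So it is not attached to $F_0$, which is $\pi_1$–injective. It is therefore attached either to the top of a window labelled $+$ or to the bottom of a window labelled $-$. Such a window is degenerate.

Let $u$ be the number of these discs, and let $-z$ be the total index of the layers in the windows. Then
$$z+|\mathrm{ind}(F_0)|\le u+v-1.$$
In particular $u+v\ge1$. Since $|F_0\cap\Gamma|\le2v$, we also get $\|F_0\|=O(u+v)$.

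Assign to each $T_j$ its meridian discs. Assign to each $Y_i$ its vertical arcs and those of the $u$ discs which are attached to its window. Some parameter receives a number $n$ of objects with $u+v=O(n)$. Then $z=O(n)$ and $\|F_0\|=O(n)$.

**Step 4: the conclusion.** Suppose that this parameter is $r_j$. Then $\partial F_0\cap T_j$ consists of $n$ curves of slope $r_j$, and Lemma 4.3(b) gives conclusion 3.

Suppose that it is $\phi_i$ and the window is not degenerate. For each of the $n$ vertical arcs $e$, let $y_l(e)$ be the arc of $c_l$ which ends on $e$. Its isotopy class changes across a layer only if the component of the layer containing it has negative index. Such a component $X$ has at most $4|\mathrm{ind}(X)|$ vertical sides. So the total number of changes in the window, summed over $e$, is at most $4z=O(n)$.

If the top side is rigid then $b=m$, and $\sum_e i(y_m(e),\gamma)=O(n)$ by Lemma 4.3(b). The same holds at the bottom. By averaging, there is one $e$ for which the number of changes and these intersection numbers are all bounded. For this $e$, the arcs $y_a(e)$ and $y_b(e)$ are near each other.

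If $Y_i$ is circular, then $a=0$ and $b=m$, and Lemma 4.3(c) gives conclusion 2. Otherwise $y_b(e)$ is near $\Omega_i^+$:

- for a rigid side, by the choice of $e$;
- for a twisted side, by Lemma 4.3(c), since $b=m$;
- for a compressible side, by Lemma 4.3(a) if $b=m$, and by the label on $c_{b+1}$ if $b<m$.

In the same way $y_a(e)$ is near $\phi_i\Omega_i^-$. This gives conclusion 1.

Finally suppose that the window is degenerate, say $a=b=m$ with label $-$. Then $c_m$ has at least $n/2$ essential components, and each is within distance 1 of $\phi_i\Omega_i^-$. If the top side is rigid, one of them meets $\gamma$ boundedly often, by Lemma 4.3(b). Otherwise all of them are near $\Omega_i^+$, by Lemma 4.3(a) or (c). Again conclusion 1 holds. ∎

### 4.4 Proof of Theorem 4.1

We try to remove each parameter in turn.

For a non-circular $Y_i$, use Proposition 3.6(a) to replace $\phi_i$ by $g_+^{-1}\phi_ig_-$. This does not change $M$, because $g_\pm$ extend over $N$. For a circular $Y_i$, try each $g$ from Proposition 3.6(b). Extending $g$ across the product replaces $\phi_i$ by $\iota_i^{-1}g^{-1}\psi_ig$, again without changing $M$.

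If conclusion 1 or 2 of Proposition 4.4 holds for $Y_i$, then one of the classes so obtained moves $o$ a bounded distance. Proposition 3.7 then factors it. Whenever a factorization is found, we perform the factors along parallel copies of $Y_i$ and absorb those from the finite list into $M_0$. This presents $M$ by a scheme of lower weight, taken from a finite list.

Suppose that $r_j$ satisfies conclusion 3. If there are two test slopes, then $r_j$ lies in a finite list. If there is only one, twist along an annulus from Lemma 4.2(b) until $r_j$ lies in a finite list. At the other end of the annulus, this changes one other parameter, or the identification of $S$, by a power of a Dehn twist. In either case we fill $T_j$ in $M_0$, which lowers the weight.

If no parameter can be removed, then $S$ is incompressible in $M$, by Proposition 4.4.

Each scheme calls on only finitely many lower ones, and the ordering is well-founded. So the number of steps is bounded in terms of the first scheme. Each step is fast, with an exponent that does not depend on the scheme, and hence so is the whole algorithm. ∎

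## 5 The halting theorem

Let $K$ be given by a diagram with $k$ crossings and treewidth at most $w$. Constants may now depend on $w$.

### 5.1 Constructing the spheres

At a nugatory crossing, $K$ is a connected sum of knots whose diagrams are minors of the given one. We treat the summands separately, so we may assume that the diagram is 2–connected.

Its carving width is $O(w)$. A bond carving decomposition of least width can be found in polynomial time [ST], and it is realized by disjoint Jordan curves [dMPSS]. There are $O(k)$ curves, and each meets the diagram in at most $W=O(w)$ points. They cut the projection sphere into discs containing one crossing and pairs of pants containing none.

Cap the curves off above and below the projection sphere. This gives disjoint spheres which cut $(S^3,K)$ into tangles from a finite list. We call these tangles *pieces*. Each sphere is *marked*, that is, identified with a standard punctured sphere. These spheres have *generation* 0. A sphere is *large* if it meets $K$ more than twice.

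Suppose that a curve $c$ on a sphere $G$ of generation $j$ compresses in the exterior of an adjacent piece. It is essential, because meridians of $K$ are non-trivial. Compressing replaces $G$ by two spheres $G_A$ and $G_B$ of generation $j+1$, which we mark as in Section 3.1. Each meets $K$ at least twice. So an original sphere and its descendants undergo fewer than $W/2$ compressions in all.

**Lemma 5.1.** *Suppose that all compressions are along curves of size $O(k)$. Then the exteriors of the pieces can be maintained, fast, as schemes from a finite list with inputs of size $O(k)$. For a large sphere and an adjacent piece we can decide, fast, whether there is a compressing curve. If there is, we can find one whose length is within a factor $3/2$ of the least.*

*Proof.* We describe a piece as a fixed tangle, reglued by mapping classes along some punctured spheres.

By $(\ast)$, the piece containing the disc splits into two pieces, each obtained by erasing strands and holes. This applies maps $f_A$ to its parameters. The piece on the other side of $G$ gains the region between $G$ and $G_A\cup G_B$. That region is a standard one, attached by the class $g$ of Lemma 3.1, so this piece gains one parameter. Every piece arises from an original one by boundedly many such operations. This proves the first claim.

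For the second claim, apply Theorem 4.1. If it returns a curve $c$, split the piece along $c$ and find complete systems on $G_A$ and $G_B$ recursively. Carry them into the two sides of $c$, using the embeddings and the class $g$ of Lemma 3.1. Together with $c$ they form a complete system on $G$. The recursion has bounded depth. Now apply Proposition 3.3. ∎

### 5.2 An upper bound on the compressing curves

A compression in one piece changes its neighbour, so sizes might grow along a long chain of pieces. We prevent this by refusing to use long curves. Let $C$ be a sufficiently large constant, and put
$$\Lambda_j=2^{6^jCk}.$$
A compression of a sphere of generation $j$ is *short* if its curve has length at most $2\Lambda_j^2$. Since $j<W/2$, such a curve has size $O(k)$.

**Halting Theorem 5.2.** *Let $K$ be the unknot. Suppose that a large sphere remains after some sequence of short compressions. Then some sphere, of generation $j$ say, has a curve of length at most $\Lambda_j^2$ which compresses in an adjacent piece.*

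*Proof.* Let $D$ be a disc bounded by $K$ and transverse to the spheres. Write $\ell_G(D)$ for the sum of $1+\ell(a)$ over the components $a$ of $D\cap G$. We claim that $D$ can be chosen so that $\ell_G(D)\le\Lambda_j$ for every large sphere $G$ of generation $j$.

At the start, triangulate the exterior of $K$ with $O(k)$ tetrahedra, so that the spheres and their reference arcs are subcomplexes. Take the disc of Fact 2.6, and extend it across the neighbourhood of $K$. The extension joins up arcs on each sphere by paths which go at most once round a puncture. This gives the claim in generation 0.

Now let $G$ be compressed along a disc $E$ with boundary $c$. Swapping a subdisc of $D$ along a circle only deletes components from its intersections with the spheres. So we may assume that $D\cap G$ has no null-homotopic circles, that it is in minimal position with $c$, and that $D\cap E$ consists of arcs.

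There are $O(\Lambda_j\ell(c))$ such arcs. Under the marking of $G_A$ or $G_B$, each is homotopic to a segment of $c$. Forgetting punctures multiplies lengths by at most a constant. Hence
$$\ell_{G_A}(D),\ \ell_{G_B}(D)=O\big(\Lambda_j+\Lambda_j\ell(c)^2\big)=O(\Lambda_j^5).$$
This is at most $\Lambda_{j+1}$ when $C$ is large. *The lengths on all the other spheres do not increase.* This proves the claim.

Remove by swaps all circles of intersection which are null-homotopic in the punctured spheres. If any circle remains, take one which is innermost on $D$. It compresses in an adjacent piece, so it lies on a large sphere, and its length is at most $\Lambda_j$.

Otherwise $D$ meets the spheres only in arcs. Among the arcs on large spheres, take one, $a\subset G$, which is outermost on $D$. Let $D_1$ be the region of $D$ adjacent to $a$ on the outer side. It lies in a single piece. Its other boundary arcs, apart from segments of $K$, lie on spheres which meet $K$ twice.

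Add to $D_1$ the balls behind those spheres. The frontier of a regular neighbourhood of the union is a disc in the same piece, and it misses $K$. Its boundary is the curve on $G$ surrounding $a$. This curve is essential because $G$ is large. Its length is $O(\Lambda_j)$, which is at most $\Lambda_j^2$. ∎

## 6 The algorithm

```
(1) construct the spheres and pieces of Section 5.1
(2) while some large sphere, of generation j, has an adjacent piece
      for which Lemma 5.1 returns a curve of length <= 2(Lambda_j)^2
(3)     compress along that curve and update the pieces
(4) if a large sphere remains, output KNOTTED and stop
(5) for each piece
(6)     fill each hole with a ball containing an unknotted arc
(7)     apply Theorem 4.1 to the boundary torus of the resulting knot
(8) if all these tori compress, output UNKNOT; otherwise output KNOTTED
```

**Theorem 6.1.** *This algorithm decides whether $K$ is the unknot. It runs in time $O(k^\nu)$, for an absolute constant $\nu$.*

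*Proof.* Suppose that $K$ is the unknot and that a large sphere is present. The Halting Theorem gives a compressing curve of length at most $\Lambda_j^2$. Lemma 5.1 then returns one of length at most $\frac32\Lambda_j^2$, so the loop continues. Thus line (4) is correct.

If we reach line (5), every sphere meets $K$ twice. So $K$ is the connected sum of the knots formed in line (6). It is trivial exactly when they all are, that is, when all their boundary tori compress.

There are $O(k)$ compressions, and each is preceded by $O(k)$ tests. By Lemma 5.1, every test is a fast algorithm on an input of size $O(k)$. The same holds for the $O(k)$ tests in line (7). Enlarging $\nu$ by an absolute amount accounts for these factors and for line (1). ∎

This proves Theorem 1.1.

**Remarks on the running time.** The dependence on $w$ enters through the induction of Section 4. Each step there replaces $M_0$ by a more complicated manifold, and the next constant $R$ depends on the fundamental surfaces of that manifold. The resulting constants are presumably far too large for practical use. Diagrams with $k$ crossings can have treewidth of order $\sqrt k$, so our method gives no new bound for arbitrary diagrams.
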